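# Lacunary spectra on measurable sets: Kovrizhkin's conjecture and the optimal exponents in Nazarov's inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kovrizhkin's conjecture in full: the Logvinenko–Sereda theorem holds for every union of unit intervals placed at a Zygmund lacunary set. We also find the optimal exponents in the corresponding inequalities on the circle. For Rademacher and Hadamard lacunary Fourier series the constant is $\exp(C\log^2(2/|E|))$; Nazarov, Nishry and Sodin had placed the Rademacher exponent between 2 and 6. For Zygmund spectra we improve Nazarov's constant $\exp(C|E|^{-2-\varepsilon})$ to $\exp(C|E|^{-1-\varepsilon})$. Hence $\log|f|\in L^p$ for all $p<1$, and we show that this fails for $p=1$.

## 1. Results

Write $e(x)=e^{2\pi ix}$ and $e_\lambda(x)=e(\lambda x)$. Call $\Lambda\subset\mathbb R$ an *$N$-Zygmund set* if each half-open unit interval contains $\lambda-\lambda'$ for at most $N$ pairs of distinct $\lambda,\lambda'\in\Lambda$. For $\Lambda\subset\mathbb Z^d$ the term means that each nonzero vector has at most $N$ representations $\lambda-\lambda'$. A measurable set $E\subset\mathbb R$ is *$(\Delta,\gamma)$-thick* if $|E\cap I|\ge\gamma\Delta$ for every interval $I$ of length $\Delta$.

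Kovrizhkin [K2] conjectured that the Logvinenko–Sereda theorem holds for spectra $\Lambda+[0,1]$ with $\Lambda$ a Zygmund set. He proved this for finite $\Lambda$ [K1], and when $\gamma$ is close to 1 or the spectral intervals are short enough [K2]. Jaye and Mitkovski [JM] treated a class of sparse spectra, with $E$ replaced by a neighbourhood of $E$. Saucedo and Tikhonov [ST] proved the conjecture for $\Lambda\subset\mathbb R_+$ under a strictly stronger lacunarity condition. We remove both of their restrictions.

**Theorem A.** *If $\Lambda\subset\mathbb R$ is an $N$-Zygmund set and $E$ is $(\Delta,\gamma)$-thick, then every $f\in L^2(\mathbb R)$ with spectrum in $\Lambda+[0,1]$ satisfies*
$$\|f\|_{L^2(\mathbb R)}\le C(N,\Delta,\gamma)\,\|f\|_{L^2(E)}.$$

On the circle the question is the size of the constant. Let $\xi_k$ be independent random signs on a probability space $\Omega$, and let $\mu$ be the product measure on $\Omega\times\mathbb T$.

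**Theorem B.** (i) *Let $f=\sum_k a_k\xi_k(\omega)e(k\theta)$ with $(a_k)\in\ell^2$, and let $b=b(\omega)$ satisfy $|b|\le\|f\|_2/2$. For every $E\subset\Omega\times\mathbb T$ of positive measure,*
$$\|f\|_2^2\le\exp\Big(C\log^2\frac2{\mu(E)}\Big)\int_E|f-b|^2\,d\mu .$$

(ii) *The same inequality holds on $\mathbb T$, with $b$ constant and $C=C(q)$, if $f$ has spectrum in $\{\pm n_j\}$, where $n_{j+1}/n_j\ge q>1$.*

*In both cases the exponent 2 is optimal.*

Nazarov, Nishry and Sodin [NNS] proved (i) with exponent 6 and showed that no exponent below 2 is possible. Nazarov [N2] had proved the Hadamard case with a larger power of the logarithm. For $\|f\|_2=1$ and $p\ge1$, part (i) gives $\int|\log|f||^p\,d\mu\le(Cp)^{2p}$ in place of $(Cp)^{6p}$.

**Theorem C.** *Let $\varepsilon>0$, and let $f\in L^2(\mathbb T^d)$ have spectrum in an $N$-Zygmund set. For every $E\subset\mathbb T^d$ of positive measure,*
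$$\|f\|_2^2\le\exp\big(C_\varepsilon (N/|E|)^{1+\varepsilon}\big)\int_E|f|^2 .$$
*In particular $\log|f|\in L^p$ for all $p<1$ if $f\ne0$. On the other hand, some nonzero $f\in L^2(\mathbb T)$ with 3-Zygmund spectrum has $\log|f|\notin L^1$. So no exponent below 1 is possible.*

The previous exponent was $2+\varepsilon$, due to Nazarov [N1, Ch. 3]. Theorem C applies to periodic Schrödinger waves $\sum a_ke(kx+k^2t)$ observed on arbitrary measurable subsets of space-time ($N=1$), and to all Laplace eigenfunctions on $\mathbb T^2$ ($N=2$). We do not decide whether $\varepsilon=0$ is admissible, and we do not optimize the constant in Theorem A.

**Method.** We start from Nazarov's technique of small shifts [N1, NNS]: if $f$ is small on $E$, its short translates are almost linearly dependent, and this spreads the smallness. On the line the dependence varies with the point. We control it through an entire curve in a Grassmannian and run a density increment on long intervals (§3). On the circle we use random shifts in place of arithmetic progressions (§§4–5). Theorem C also needs a local Remez inequality, which we prove by a bootstrap (§§6–7).

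Throughout, $c,C>0$ are constants, $kJ$ is the concentric dilate of an interval $J$, and $\mathcal Q_\tau$ is the family of dyadic intervals of length $\tau$.

## 2. Exponential polynomials

The *order* of $p=\sum_jP_j(x)e^{\zeta_jx}$ is $\sum_j(\deg P_j+1)$. Nazarov's form of Turán's lemma [N1, Ch. 1] says that, for $p$ of order at most $n$ and measurable $F\subset J$,
$$\sup_J|p|\le e^{|J|\max|\operatorname{Re}\zeta_j|}\,(C|J|/|F|)^{n-1}\sup_F|p|.$$
(Polynomial coefficients follow from constant ones by a limit.) Let $\mathcal E_n(J)$ consist of the $p$ of order at most $n$ with $|J|\max|\operatorname{Re}\zeta_j|\le n$. By Chebyshev's inequality,
$$\|p\|_{L^2(J)}\le (C|J|/|F|)^n\,\|p\|_{L^2(F)},\qquad p\in\mathcal E_n(J).\tag{2.1}$$

Given $n$, put $w_J(x)=e^{-\alpha\operatorname{dist}(x,J)}$, where $\alpha=C_0n/|J|$ and $C_0$ is a large absolute constant.

**Lemma 1.** *Let $p\in\mathcal E_n(J)$ and $w=w_J$.*

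(a) *For all $x$, $\;|p(x)|^2w(x)\le Cn\,(\operatorname{dist}(x,\partial J)+1/\alpha)^{-1}\int|p|^2w$.*

(b) *If $F\subset J$ and $|F|\ge|J|/2$, then $\int_{\mathbb R\setminus\frac32J}|p|^2w\le\frac14\int_F|p|^2$.*

(c) *If $|\frac32J\setminus F|\le cn^{-2}|J|$, then $\int|p|^2w\le2\int_F|p|^2w$.*

*Proof.* (a) We use an averaging argument going back to Borwein and Erdélyi. Let $U$ be a translation-invariant space of exponential polynomials of dimension at most $n$. The function $K(y)=\sup_{u\in U}|u(y)|^2/\int_0^h|u|^2$ is the sum of the squared moduli of an orthonormal basis. So $K(y)\le n/h$ for some $y\in[0,h]$. Translating,
$$|u(x)|^2\le\frac nh\int_{x-h}^{x+h}|u|^2 .$$
If $h=\operatorname{dist}(x,\partial J)\ge1/\alpha$, apply this to the exponential polynomial that equals $p\sqrt w$ on $[x-h,x+h]$. Otherwise apply it to $p$ with $h=1/\alpha$.

(b) Nazarov's inequality on the convex hull of $J\cup\{x\}$ gives
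$$|p(x)|^2\le|J|^{-1}e^{Cn(1+\operatorname{dist}(x,J)/|J|)}\int_F|p|^2.$$
Multiply by $w$ and integrate.

(c) By (a), the set $\frac32J\setminus F$ carries at most a quarter of $\int|p|^2w$. By (b), so does $\mathbb R\setminus\frac32J$. ∎

## 3. Proof of Theorem A

We may assume $\Delta\ge1$. Put $\eta=\gamma/4$. In this section all parameters and largeness thresholds depend only on $N,\Delta,\gamma$.

### Set-up

Suppose the theorem fails. Then for arbitrarily small $\varepsilon$ there are admissible $\Lambda,E,f$, with $\Lambda$ finite, such that $\|f\|_{L^2(E)}<\varepsilon\|f\|_2$. Fix a Schwartz function $\phi$ with spectrum in $[-1,0]$ and $|\phi|\ge1$ on $[0,1]$. The functions $g_k=f\phi(\cdot-k)$, $k\in\mathbb Z$, satisfy
$$\sum_k\big(\|g_k\|_2^2+\varepsilon^{-2}\|g_k\|_{L^2(E)}^2\big)\le C\sum_k\|g_k\|^2_{L^2[k,k+1]}.$$
So this inequality holds for a single nonzero term. After translating, normalizing and renaming, we have, for arbitrarily small $\varepsilon$,
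$$\operatorname{spec}f\subset\Lambda+[-1,1],\quad\|f\|_2=\tfrac12,\quad\|f\|_{L^2[0,1]}\ge c,\quad\|f\|_{L^2(E)}\le\varepsilon.\tag{3.1}$$

Partition the spectrum to write $f=\sum f_\lambda e_\lambda$ with $\operatorname{spec}f_\lambda\subset[-1,1]$, and discard zero terms. With $a_\lambda=2\|f_\lambda\|_2$ we have
$$\sum a_\lambda^2=1,\qquad|f_\lambda^{(k)}(z)|\le(2\pi)^ka_\lambda e^{2\pi|\operatorname{Im}z|}.$$

We use the standard large sieve bound. If each half-open unit interval contains at most $M$ of the reals $\nu_j$, counted with multiplicity, then for vectors $c_j$ in a Hilbert space and $|J|\le1$,
$$\int_J\Big\|\sum c_je(\nu_jx)\Big\|^2dx\le CM\sum\|c_j\|^2.\tag{3.2}$$
It applies with $M\le N+1$ both to $\Lambda$ and to its nonzero differences.

For $t\in\mathbb R^m$ define the $m\times|\Lambda|$ matrix
$$G_t(z)=\big(f_\lambda(z+t_k)e(\lambda t_k)\big)_{k,\lambda}.$$
With $\mathbf e(x)=(e(\lambda x))_\lambda$ we have $G_t(x)\mathbf e(x)=(f(x+t_k))_k$. Let $F_t(z)$ be the vector of $m\times m$ minors of $G_t(z)$, and put
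$$D_t=\|F_t\|,\qquad\overline D_\tau=\Big(\tau^{-m}\int_{[0,\tau]^m}D_t^2\,dt\Big)^{1/2}.$$

Let $u$ be $\log D_t$ or $\log\overline D_\tau$. Then $u$ is subharmonic or identically $-\infty$, and $u(z)\le2\pi m|\operatorname{Im}z|$ by Hadamard's inequality. So $u-2\pi m|\operatorname{Im}z|$ is at most the Poisson integral of $u|_{\mathbb R}$. Averaging over a circle of radius $R$ about $x_0\in\mathbb R$ gives
$$u(x_0)\le2\pi mR-c\int_{\mathbb R}\frac{R\,|u(x)|}{R^2+(x-x_0)^2}\,dx.\tag{3.3}$$

### Simultaneous smallness forces small minors

**Lemma 2.** *There are $m$ and $B\ge1$ with the following property. Let $I$ be an interval of length $R\ge1$, and let $t\in\mathbb R^m$. Suppose that $\max_k|f(x+t_k)|\le e^{-BR}$ on a subset of $I$ of measure at least $\eta R/2$. Then $D_t\le e^{-R}$ on $I$.*

*Proof.* Drop the index $t$, and suppose $D(x_0)>e^{-R}$ for some $x_0\in I$. By (3.3), $\int_I|\log D|\le CmR^2$. Hence
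$$D\ge e^{-CmR/\eta}\quad\text{on $I$, outside a set of measure }\eta R/8.\tag{3.4}$$

For real $y$, let $P(y)$ be the orthogonal projection onto the range of $G(y)^*$. It has rank $m$ off the isolated zeros of $F$. It extends smoothly through them, since we may divide the Plücker vector $F$ by a power of $z-y$. We claim that
$$\int_I\|P'(y)\|_{HS}\,dy\le CmR.\tag{3.5}$$

The Plücker embedding gives $\|P'\|_{HS}=\sqrt2\,v$. Here $v=\|F'_\perp\|/\|F\|$, and $F'_\perp$ is the component of $F'$ orthogonal to $F$. Let $h$ be a linear combination of the coordinates of $F$ with independent standard complex Gaussian coefficients. At a fixed $y$, the ratio $h'/h$ is a constant plus $vZ_2/Z_1$, where $Z_1,Z_2$ are independent standard complex Gaussians. By symmetry, $v\le C\,\mathbb E|\operatorname{Im}(h'/h)|$.

Put $M=1+\log\big(\max_{|z-x_0|\le4R}|h(z)|/|h(x_0)|\big)$. By Jensen's formula, $h$ has at most $CM$ zeros $z_j$ in $|z-x_0|\le2R$. By Landau's lemma [T, §3.9],
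$$h'(y)/h(y)=\sum_j(y-z_j)^{-1}+O(M/R)\qquad(y\in I).$$
Each zero contributes at most $\pi$ to $\int_I|\operatorname{Im}(h'/h)|$, so this integral is at most $CM$. Finally, $\mathbb E\log|h(x_0)|\ge-R-C$, and subharmonicity gives $\mathbb E\max_{|z-x_0|\le4R}|h|^2\le Ce^{20\pi mR}$. Thus $\mathbb EM\le CmR$, which proves (3.5).

Now put $H(x,y)=\|P(y)\mathbf e(x)\|^2-m$. Since $\operatorname{tr}P=m$, only the off-diagonal entries of $P$ occur in $H$. For an interval $J$ with $\frac12\le|J|\le1$, (3.2) gives
$$\|H(\cdot,y)\|_{L^2(J)}\le C\sqrt{Nm},\qquad\|\partial_yH(\cdot,y)\|_{L^2(J)}\le C\sqrt N\,\|P'(y)\|_{HS}.$$
For $x\in J$ we have $H(x,x)^2\le2\int_J(H^2+|H\,\partial_yH|)(x,y)\,dy$. Integrate in $x$, sum over a partition of $I$, and use (3.5):
$$\int_IH(x,x)^2\,dx\le CNm^{3/2}R.$$
Fix $m\ge C(N/\eta)^2$. Then $\|P(x)\mathbf e(x)\|^2\ge m/2$ on $I$, outside a set of measure $\eta R/8$.

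Some point $x$ of the set in the hypothesis avoids both exceptional sets. Since $\|G(x)\|\le\sqrt m$, the $m$-th singular value of $G(x)$ is at least $m^{-m/2}D(x)$. Therefore
$$\sqrt m\,e^{-BR}\ge\|G(x)\mathbf e(x)\|\ge m^{-m/2}e^{-CmR/\eta}\sqrt{m/2}.$$
This is false for large $B$. ∎

Fix these $m$ and $B$. Put $\sigma=\eta/(2m)$ and $\delta=\sigma/32$.

### Small minors spread smallness

**Lemma 3.** *Let $R$ be large, $0<\tau\le\Delta$ and $|I|\le R$. Suppose $\overline D_\tau\le e^{-R}$ on $I$. Let $Y$ be the set of $x\in I$ such that $|f|\le e^{-R}$ on a subset of $[x,x+\tau]$ of measure at least $\delta\tau$. Then*
$$\int_Y\frac1\tau\int_0^\tau|f(x+s)|^2\,ds\,dx\le e^{-R/(5m)}.$$

*Proof.* Norms are taken in $L^2([0,\tau],ds/\tau)$. Put $h=e^{-R/(4m)}$. Fix $x_0\in I$ and let $u_\lambda(s)=f_\lambda(x_0+s)e(\lambda s)/a_\lambda$, so that $\|u_\lambda\|\le1$. By Andréief's identity,
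$$\overline D_\tau(x_0)^2=\sum_{\lambda_1,\dots,\lambda_m}a_{\lambda_1}^2\cdots a_{\lambda_m}^2\det\operatorname{Gram}(u_{\lambda_1},\dots,u_{\lambda_m}).$$

Call a tuple of the $u_\lambda$ *separated* if each member is at distance at least $h$ from the span of its predecessors. Suppose that every separated tuple of length less than $m$, including the empty one, had separated one-step extensions of total weight $\sum a_\lambda^2\ge h^2$. Then the sum above would be at least $h^{4m}=e^{-R}$, contrary to the hypothesis. So some separated tuple of length less than $m$ spans a space $U$ with
$$\sum_\lambda a_\lambda^2\operatorname{dist}(u_\lambda,U)^2\le2h^2.\tag{3.6}$$

By Cramer's rule, each $u\in U$ has coefficients at most $h^{-m}\|u\|$ in this tuple. As in [K1], replace each $f_\lambda(x_0+s)/a_\lambda$ by its Taylor polynomial of degree less than $k=\lceil2R/\log R\rceil$. The error is at most $(2\pi\Delta)^k/k!\le e^{-R}$. So $u$ is within $me^{-3R/4}\|u\|$ of an element of $\mathcal E_{mk}([0,\tau])$. Since $mk=o(R)$, (2.1) gives
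$$\|u\|\le e^{o(R)}\|u1_F\|\qquad(u\in U,\ F\subset[0,\tau],\ |F|\ge\delta\tau).\tag{3.7}$$

For $x\in J=[x_0,x_0+h]$ put $v_x(s)=f(x+s)$. Then
$$v_x(s)=\sum_\lambda a_\lambda u_\lambda(s)e(\lambda x)+\int_{x_0}^x\sum_\lambda f_\lambda'(y+s)e(\lambda s)e(\lambda x)\,dy.$$
Apply (3.2) and (3.6) to the first term, and Cauchy–Schwarz in $y$ followed by (3.2) to the second. This gives $\int_J\operatorname{dist}(v_x,U)^2dx\le CNh^2$.

For $x\in Y$, (3.7) gives $\|v_x\|\le e^{o(R)}(e^{-R}+\operatorname{dist}(v_x,U))$. Hence $\int_{Y\cap J}\|v_x\|^2dx\le e^{o(R)}h^2$. Summing over at most $R/h+1$ intervals $J$ proves the lemma. ∎

### A density increment

**Lemma 4.** *There are $\theta>0$ and $R_0$ with the following property. If $|I|=R\ge R_0$ and $|f|\le e^{-R}$ on a subset of $I$ of measure at least $\eta R$, then $\overline D_\Delta\le e^{-\theta R}$ on a subinterval of $I$ of length at least $\theta R$.*

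*Proof.* For an interval $J$ put $A_J=\{x\in J:|f(x)|\le e^{-B|J|}\}$, and call $|A_J|/|J|$ the *density* of $J$. One of $\lceil B\rceil$ equal parts of $I$ has density at least $\eta$.

We show that every sufficiently long $J$ of density at least $\eta$ satisfies one of two alternatives:

- $\overline D_\Delta\le e^{-|J|}$ on $J$; or
- one of $\lceil10mB\rceil$ equal parts of $J$ has density larger by at least $\sigma/16$.

The second can occur at most $16/\sigma$ times in succession, so this proves the lemma.

Write $A=A_J$ and $\ell=|J|$. The function $d(t)=|A\setminus(A-t)|$ is continuous, even and subadditive, and $d(0)=0$. Let $\tau\in(0,\Delta]$ be maximal with $d\le\sigma\ell$ on $[0,\tau]$. For $t\in[0,\tau]^m$, the set $A\cap\bigcap_k(A-t_k)$ has measure at least $\eta\ell/2$. So Lemma 2 gives $\overline D_\tau\le e^{-\ell}$ on $J$. If $\tau=\Delta$, the first alternative holds.

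Otherwise $d(\tau)=\sigma\ell$. Put $p(x)=|A\cap[x,x+\tau]|/\tau$. Since $d(\tau)\le2d(t)+2d(\tau/2-t)$,
$$\int_{\mathbb R}p(1-p)=\frac2{\tau^2}\int_0^\tau(\tau-t)d(t)\,dt\ge\frac1\tau\int_0^{\tau/2}d(t)\,dt\ge\frac{\sigma\ell}8.$$
Consider the pairs $(x,s)\in J\times[0,\tau]$ with $p(x)\ge\delta$ and $x+s\in J\setminus A$. Their $dx\,ds/\tau$-measure is at least $\sigma\ell/8-\delta\ell-2\Delta$. By Lemma 3, those with $|f(x+s)|>e^{-\ell/(10m)}$ have measure at most 1. Thus $|f|\le e^{-\ell/(10m)}$ on a subset of $J$ of measure at least $|A|+\sigma\ell/16$. This gives the second alternative. ∎

### Conclusion

If $R\le\frac12\log(1/\varepsilon)$, then (3.1) gives $|f|\le e^{-R}$ on $E$ outside a set of measure $\varepsilon$. So Lemma 4 applies to $[R,2R]$ for every large dyadic $R\le\frac12\log(1/\varepsilon)$.

Use (3.3) for $u=\log\overline D_\Delta$, with radius 1 and $x_0\in[-\Delta,1]$. Each of these dyadic intervals contributes at least $c\theta^2$ to the integral. For small $\varepsilon$ we obtain
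$$\overline D_\Delta\le e^{-R_*}\ \text{ on }[-\Delta,1],\qquad R_*=c\theta^2\log\log(1/\varepsilon).$$
Apply Lemma 3 with $R=R_*$, $\tau=\Delta$ and $I=[-\Delta,1]$. By thickness $Y=I$. Hence $\int_0^1|f|^2\le e^{-R_*/(5m)}$, which contradicts (3.1) as $\varepsilon\to0$. ∎

## 4. Random shifts and local structure

The first lemma uses distances to the span of the other vectors, as is common in random matrix theory.

**Lemma 5.** *Let $V$ be a finite-dimensional Hilbert space of functions, $\Phi:I\to V$ a continuous map on an interval, $m$ even, and $\rho>0$. Call $t\in I^m$ free if there are orthonormal $g_1,\dots,g_{m/2}\in V$ such that, pointwise,*
$$\sum_i|g_i|^2\le m\rho^{-2}\sum_k|\Phi(t_k)|^2 .$$
*Then one of the following holds.*

(i) *For some subspace $W$ with $\dim W<m$, we have $\operatorname{dist}(\Phi(s),W)\le\rho$ on a set of measure at least $|I|/8$.*

(ii) *For every $F\subset I$ with $|F|\ge|I|/2$, at least half of $F^m$ is free.*

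*Proof.* Suppose (i) fails, and choose $t$ uniformly in $F^m$. Each $\Phi(t_k)$ lies within $\rho$ of the span of the others with probability at most $1/4$. So with probability at least $1/2$ there are $m/2$ indices for which this does not happen.

Every combination $g=\sum c_k\Phi(t_k)$ over these indices satisfies $|c_k|\le\|g\|/\rho$. Take an orthonormal basis $(g_i)$ of their span, and use $\sum_i|g_i(x)|^2=\sup_{\|g\|=1}|g(x)|^2$. ∎

The next lemma is the volume sampling theorem of Deshpande, Rademacher, Vempala and Wang [DRVW].

**Lemma 6.** *Let $(v_j)$ be finitely many vectors in a Hilbert space, and let $U$ be a subspace with $\dim U\le n$. Then some $n$ or fewer of the $v_j$ span a space $U'$ with*
$$\sum_j\operatorname{dist}(v_j,U')^2\le(n+1)\sum_j\operatorname{dist}(v_j,U)^2.$$

*Proof.* We may assume that the $v_j$ span more than $n$ dimensions. Let $\sigma_1\ge\sigma_2\ge\dots$ be the eigenvalues of their Gram matrix, and $s_k$ the elementary symmetric functions of these. Choose $n$ of the vectors with probability proportional to their Gram determinant. The expected left side is
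$$(n+1)s_{n+1}/s_n\le(n+1)\sum_{i>n}\sigma_i\le(n+1)\sum_j\operatorname{dist}(v_j,U)^2.\qquad∎$$

### The setting

Let $X=\Omega\times\mathbb T$, where $\Omega$ is a point in the deterministic cases. Shifts $f_s(x)=f(x+s)$ act on the second coordinate. Intervals in $X$ lie in the fibres $\{\omega\}\times\mathbb T$, and functions on $\mathbb T$ are regarded as periodic. Let $V$ be the span of finitely many $\varphi_\lambda=\xi_\lambda(\omega)e(\lambda\theta)$, with $|\xi_\lambda|=1$. Assume that
$$\mu\Big\{\sum_{i\le k}|g_i|^2\le k/2\Big\}\le\psi(k)\quad\text{for all orthonormal }g_1,\dots,g_k\in V.\tag{4.1}$$

Let $f=\sum a_\lambda\varphi_\lambda\in V$ with $\|f\|_2=1$, and let $|b(\omega)|\le\frac12$. For $\kappa>0$ put
$$E=\{|f-b|\le\kappa\},\qquad\gamma=\gamma(\kappa)=\mu(E),$$
and assume $\gamma>0$. By Chebyshev's inequality and approximation in $L^2$, the inequalities in Theorems B and C reduce to the corresponding upper bounds for $\log(1/\kappa)$ in terms of $\gamma$.

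Put $q(Q)=|Q\setminus E|/|Q|$. Given $0<\delta\le1/8$, let $\tau\le1/2$ be the largest dyadic number for which the intervals of $\mathcal Q_\tau$ with $q\le\delta$ have total measure at least $\gamma/2$. It exists by Lebesgue's density theorem. By maximality,
$$\text{if }\tau<\tfrac12,\text{ at least half of $E$ lies in intervals of $\mathcal Q_{2\tau}$ with }q>\delta.\tag{4.2}$$

**Lemma 7.** *Let $m$ be large and even, with $\psi(m/2)<\gamma(1-2\delta)^m/16$. Take $(r,M)$ to be either $(m+1,C^m)$ or $(\lceil Cm\log m\rceil,m^C)$.*

(a) *There are $p_Q\in\mathcal E_r(3Q)$, for $Q\in\mathcal Q_{2\tau}$, with*
$$\mathbb E\sum_Q\int_{3Q}|f-b-p_Q|^2\le M\kappa^2.$$

(b) *If $\tau=\frac12$, then $\kappa\ge C^{-m}\sqrt\gamma$.*

(c) *Let $0<\delta_0\le\frac12$. If at least a quarter of $E$ lies in intervals of $\mathcal Q_{2\tau}$ with $q>\delta_0$, then*
$$\gamma\big(C^r\sqrt{M/(\delta_0\gamma)}\,\kappa\big)\ge(1+\delta_0/8)\,\gamma.$$

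*Proof.* (a) Let $X_0$ be the part of $E$ lying in the left halves of the intervals of $\mathcal Q_\tau$ with $q\le\delta$. Then $\mu(X_0)\ge\gamma/8$. For $x\in X_0$, the set $F_x=\{s\in[0,\tau/2]:x+s\in E\}$ has relative measure at least $1-2\delta$.

Apply Lemma 5 to $\Phi(s)=f_s-f$ on $[0,\tau/2]$, with $\rho=4\sqrt m\,\kappa$. If $t$ is free and $t\in F_x^m$, then $|\Phi(t_k)(x)|\le2\kappa$ for all $k$, so $\sum|g_i(x)|^2\le m/4$. Hence for each free $t$,
$$\mu\{x\in X_0:t\in F_x^m\}\le\psi(m/2).$$
If alternative (ii) held, Fubini's theorem would give $\gamma(1-2\delta)^m/16\le\psi(m/2)$. So (i) holds. Adding $f$ to $W$, we get $\dim W\le m$ and $\operatorname{dist}(f_s,W)\le\rho$ on a set $F$ with $|F|\ge\tau/16$.

Thus the kernel $a_\lambda e(\lambda s)$ on $\Lambda\times F$ is within $\rho|F|^{1/2}$, in Hilbert–Schmidt norm, of a kernel of rank at most $m$. By Lemma 6 there are a space $U$ spanned by at most $m$ of the $e_\lambda$, and functions $u_\lambda\in U$, with
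$$\sum|a_\lambda|^2\|e_\lambda-u_\lambda\|^2_{L^2(F)}\le(m+1)\rho^2|F|.$$
Put $I=[-4\tau,4\tau]$. Applying (2.1) to each $e_\lambda-u_\lambda$ gives
$$\sum|a_\lambda|^2\|e_\lambda-u_\lambda\|^2_{L^2(I)}\le M\tau\kappa^2\tag{4.3}$$
with $M=C^m$.

For the second choice of $(r,M)$, first cover $\frac32I$, up to measure $m^{-3}\tau$, by $C\log m$ translates $F+t$. Independent uniform $t\in[-7\tau,7\tau]$ achieve this on average. Replace $F$ by the union of these translates, and $W$ by the sum of the corresponding translates of $W$. Now apply Lemma 6, and use Lemma 1(c) in place of (2.1). This gives (4.3) with $M=m^C$ and $\dim U<r$.

By Parseval's identity, the left side of (4.3) equals
$$\int_X\int_I\Big|f(x+s)-\sum a_\lambda\varphi_\lambda(x)u_\lambda(s)\Big|^2ds\,d\mu(x).$$
For $x\in Q$ we have $3Q\subset x+I$. So it suffices to let $p_Q+b$ be the best approximation to $f$ on $3Q$ from $U$.

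(b) With probability at least $\gamma/2$, the fibre of $E$ has measure at least $1/4$. On every fibre, $\|f-b\|_{L^2(\mathbb T)}\ge1/2$. So (a) and (2.1) give $\gamma/8\le C^m\kappa^2$.

(c) We use the Krylov–Safonov covering. Inside the intervals in question, take the maximal dyadic subintervals with $q\le\delta_0$. Then take the maximal intervals among their parents. These are disjoint, satisfy $\delta_0<q\le3/4$, and cover almost all of the relevant part of $E$. So their union $H$ has $\mu(H\setminus E)\ge\delta_0\gamma/4$. By (a) and (2.1) on each of them, $\int_H|f-b|^2d\mu\le C^rM\kappa^2$. Apply Chebyshev's inequality. ∎

## 5. Proof of the inequality in Theorem B

We first verify (4.1) with $\psi(k)=Ce^{-ck}$. For orthonormal $g_1,\dots,g_k$,
$$\sum|g_i|^2-k=\sum_{\lambda\ne\lambda'}P_{\lambda\lambda'}\varphi_\lambda\overline{\varphi_{\lambda'}}=:Z,\tag{5.1}$$
where $P$ is an orthogonal projection of rank $k$. By Markov's inequality with $p=ck$, it suffices to prove that $\|Z\|_p\le C(\sqrt{pk}+p)$ for $p\ge2$.

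The Hanson–Wright inequality [RV] states that, for independent signs $\epsilon_j$,
$$\Big\|\sum_{j\ne l}M_{jl}\epsilon_j\epsilon_l\Big\|_p\le C\big(\sqrt p\,\|M\|_{HS}+p\|M\|\big).$$
In case (i), apply it for each fixed $\theta$.

In case (ii), the terms with $\lambda'=-\lambda$ form a Hadamard series. Its $L^p$ norm is at most $C\sqrt{pk}$ by Zygmund's classical inequality. Split the indices $j$ into residue classes modulo $L=L(q)$. For large $L$, in the union of any two classes each $n_j$ exceeds the sum of the smaller ones. The remaining terms of $Z$ then split into $L^2$ multilinear quadratic forms $Z'$ in the variables $z_j=e(n_j\theta)$ and their conjugates, each involving at most two classes.

For the indices of one such form, the Riesz product $\prod(1+\operatorname{Re}(\overline{y_j}z_j))$ is a joint probability density for $\theta$ and unimodular variables $y=(y_j)$. Both marginals are uniform. Given $\theta$, the $y_j$ are independent with means $z_j/2$. So $Z'(z)=4\,\mathbb E[Z'(y)\mid\theta]$, and $\|Z'(z)\|_p\le4\|Z'(y)\|_p$. Replace $y_j$ by $\epsilon_jy_j$, condition on $y$, and apply Hanson–Wright. The resulting matrix has operator norm $O(1)$ and Hilbert–Schmidt norm $O(\sqrt k)$. This proves the bound.

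Now fix $\delta\le1/8$ with $1-2\delta\ge e^{-c/4}$, where $\psi(k)=Ce^{-ck}$. Start from a level $\kappa$ with $\gamma(\kappa)=\gamma_0$. Take an even $m\asymp\log(2/\gamma_0)$ so large that Lemma 7 applies whenever $\gamma\ge\gamma_0$, and use the first choice of $(r,M)$.

While $\tau<1/2$, (4.2) and Lemma 7(c) show that multiplying the level by $C^m$ multiplies the measure by at least $1+\delta/8$. After at most $C\log(2/\gamma_0)$ steps we must therefore reach $\tau=1/2$. Lemma 7(b) then yields
$$\log(1/\kappa)\le C\log^2(2/\gamma_0).\qquad∎$$

## 6. Proof of the inequality in Theorem C

Here a step may gain very little measure, so its cost must be nearly proportional to its gain. The next proposition, proved in §7, provides this. Nazarov [N3] proved its analogue, with $\beta=0$, for trigonometric polynomials on the whole circle. We need arbitrary frequencies and data on a single interval.

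**Proposition 8.** *Let $\beta>0$ and $p\in\mathcal E_n(3Q)$. Let $S\subset3Q$ satisfy $|S|\le\delta|3Q|$, where $\delta\le5/6$. Then*
$$\|p\|_{L^2(Q)}\le\exp\big(C_\beta n^\beta(1+n\delta)\big)\,\|p\|_{L^2(3Q\setminus S)}.$$

The following lemma finds the intervals on which to apply it.

**Lemma 9.** *Let $m\ge4$. Partition $\mathbb R$ or $\mathbb T$ into equal intervals $Q$, and let $q(\cdot)$ denote the density of a fixed set. Let the weights $v(Q)>0$ vary by a bounded factor over any $1+\log_2m$ consecutive intervals. Suppose*
$$\sum_{q(Q)\le1/2}\min(1,mq(Q))\,v(Q)\ge d.$$
*Then there are $\delta'\in[1/m,1]$ and a family $\mathcal B$ of these intervals such that*
$$q(3Q)\le\min(4\delta',5/6)\ \text{ for }Q\in\mathcal B,\qquad\sum_{Q\in\mathcal B}q(Q)v(Q)\ge\frac{c\,\delta'd}{\log^2m}.$$

*Proof.* Put $\bar q=\max(q,1/m)$, and start at any $Q$ with $q(Q)\le1/2$. While the current interval has $q\le1/2$ and has a neighbour with $\bar q$ more than twice as large, move to that neighbour. After at most $\log_2m$ moves we stop at some $Q'$.

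Then $q(3Q')\le2\bar q(Q')$. Also $q(3Q')\le5/6$, because $Q'$ or one of its neighbours has $q\le1/2$. Moreover $\min(1,mq(Q))\le q(Q')/\bar q(Q')$. Each $Q'$ is reached from $O(\log m)$ starting intervals, so
$$\sum_{Q'}v(Q')q(Q')/\bar q(Q')\ge cd/\log m.$$
Pigeonhole over the ranges $\delta'\le\bar q(Q')<2\delta'$. ∎

**The circle.** Take $b=0$. By (5.1) and the Zygmund condition, $\|Z\|_2^2\le Nk$. So (4.1) holds with $\psi(k)=4N/k$.

Suppose $\gamma_0\le\gamma(\kappa)\le2\gamma_0$. Take a sufficiently large even $m\asymp N/\gamma_0$, and put $\delta=1/m$. Then Lemma 7 applies. We use the second choice of $(r,M)$. We claim that if $\tau<1/2$, then for some $\delta'\in[1/m,1]$,
$$\gamma\big(\kappa\exp(C_\beta r^{1+\beta}\delta')\big)\ge\gamma(\kappa)+c\,\delta'\gamma_0/\log^2m.\tag{6.1}$$

If a quarter of $E$ lies in intervals of $\mathcal Q_{2\tau}$ with $q>1/2$, then Lemma 7(c) gives (6.1) with $\delta'=1$.

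Otherwise, by (4.2), the intervals with $1/m<q\le1/2$ have total measure at least $\gamma_0/4$. Apply Lemma 9 with $v(Q)=|Q|$. The union $H$ of the resulting family satisfies $|H\setminus E|\ge c\delta'\gamma_0/\log^2m$. Proposition 8, applied to the $p_Q$, gives
$$\int_H|f|^2\le m^C\exp(C_\beta r^{1+\beta}\delta')\,\kappa^2.$$
Chebyshev's inequality now gives (6.1). Powers of $m$ are absorbed because $r\delta'\ge\log m$.

Iterate (6.1). After steps with $\sum\delta'\le C\log^2m$, either the measure exceeds $2\gamma_0$ or we reach $\tau=1/2$. The logarithm of the level has increased by at most
$$C_\beta r^{1+\beta}\log^2m\le C_\beta(N/\gamma_0)^{1+2\beta}.$$
Repeat with the new measure in place of $\gamma_0$. These costs form a geometric series, and eventually $\tau=1/2$. By Lemma 7(b), $\log(1/\kappa)\le C_\beta(N/\gamma_0)^{1+2\beta}$, as required.

**Higher dimensions.** Let $f$ be a trigonometric polynomial on $\mathbb T^d$ with $|\{|f|\le\kappa\}|\ge\gamma$. For large $K$, the function $f(\theta,K\theta,\dots,K^{d-1}\theta)$ has the same $L^2$ norm and an $N$-Zygmund spectrum. These curves equidistribute as $K\to\infty$. So for large $K$ this function has modulus less than $2\kappa$ on a set of measure at least $\gamma/2$, and the one-dimensional bound applies.

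Finally, the bound gives $|\{|f|\le e^{-s}\|f\|_2\}|\le C_\varepsilon Ns^{-1/(1+\varepsilon)}$. Hence $\log|f|\in L^p$ for $p<1$. ∎

## 7. Proof of Proposition 8

For $\beta=1$ the proposition follows from (2.1). Assume it for some $\beta$. We prove it for every exponent greater than $\beta_1=\beta/(1+\beta)$. Iterating then gives all positive exponents.

The idea is that, at suitable scales, $p$ is close to exponential polynomials of order about $n\delta$. The induction hypothesis costs less for those.

By (2.1) and monotonicity in $\delta$, we may assume that $n$ is large and $1/n\le\delta\le n^{-\beta_1}$. Rescale the interval in the statement to $[-1,1]$, so that $|S|\le6\delta$. From now on $Q$ denotes a dyadic interval.

### Notation

Put $L=\log n$, and let $\tau_0\in(n^{-2}/2,n^{-2}]$ be dyadic. Write $q_T(Q)=|T\cap Q|/|Q|$. Let $S_\tau$ be the union of the $Q\in\mathcal Q_\tau$ with $q_S(Q)>1/2$, so that $|S_\tau|\le2|S|$.

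For $a\in[1,2]$ let $d\nu=dx/(||x|-a|+1/n)$. For any set $T$, the average of $\nu(T)$ over $a$ is at most $CL|T|$. So we can fix $a$ with
$$\nu(S)+\sum_{\tau_0\le\tau\le1}\ \sum_{Q\in\mathcal Q_\tau,\,Q\subset S_\tau}\nu(3Q)\le C\delta L^2,\tag{7.1}$$
where $\tau$ is dyadic. Choosing large constants $C_1,C_2,C_3$ in this order, put
$$d=C_1\delta L^2,\qquad m=2\lceil C_2nd\rceil,\qquad r=\lceil C_3mL\rceil.$$

Let $w=w_{[-a,a]}$, whose decay rate is $\alpha\asymp n$. For a bounded set $T$ define
$$\kappa(T)^2=\int_{\mathbb R\setminus T}|p|^2w,\qquad Z_\tau(T)=\sum_{Q\in\mathcal Q_\tau}\min(1,mq_T(Q))\,\nu(3Q).$$
By Lemma 1(b), $\kappa(S)\le2\|p\|_{L^2([-3,3]\setminus S)}$. So it suffices to bound $\kappa(\emptyset)/\kappa(S)$.

### Reducing the order

**Claim.** *If $\tau\le12\delta$ and $Z_\tau(T)\le d$, there are $p_Q\in\mathcal E_r(3Q)$, for $Q\in\mathcal Q_{2\tau}$, with*
$$\sum_Q\int_{3Q}|p-p_Q|^2w\le n^Ce^{Cn\tau}\kappa(T)^2.$$

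*Proof.* Let $V$ be the span of the translates of $p$, with the norm of $L^2(w)$. Its dimension is at most $n$. The operator $A=d/dx$ on $V$ satisfies $\|A+A^*\|\le\alpha$, by integration by parts. Put $\Phi(s)=e^{sA}p=p(\cdot+s)$.

*Step 1: the orbit is close to a small subspace.* Apply Lemma 5 on $[0,\tau]$ with $\rho^2=5me^{\alpha\tau}\kappa(T)^2$. For uniformly random $t\in[0,\tau]^m$, put $T_t=\bigcup_k(T-t_k)$. A point $x$ lies in $T_t$ with probability at most $\min(1,m|T\cap[x,x+\tau]|/\tau)$. Hence $\mathbb E\,\nu(T_t)\le Z_\tau(T)\le d$.

If alternative (ii) held, some free $t$ would have $\nu(T_t)\le3d$. Lemma 1(a) gives $\sum|g_i|^2w\,dx\le Cn\,d\nu$. Using this on $T_t$ and freeness off $T_t$, we would get
$$\frac m2=\int\sum|g_i|^2w\le Cnd+m^2\rho^{-2}e^{\alpha\tau}\kappa(T)^2\le\frac m4+\frac m5.$$
So (i) holds, for some subspace $W$ and some set $F$ with $|F|\ge\tau/8$.

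Put $I=[-4\tau,4\tau]$ and $\chi=w_I$. As in Lemma 7, cover $\frac32I$ up to measure $n^{-3}\tau$ by $CL$ translates $F+t$ with $|t|\le7\tau$. The sum $W_0$ of the corresponding spaces $e^{tA}W$ has dimension at most $r$. On the union of these translates, $\operatorname{dist}(\Phi,W_0)\le e^{Cn\tau}\rho$. Every scalar coordinate of $\Phi$ lies in $\mathcal E_n(I)$, so Lemma 1(c) gives
$$\int\operatorname{dist}(\Phi,W_0)^2\chi\le\sigma:=C\tau e^{Cn\tau}\rho^2.$$

*Step 2: a Galerkin approximation.* Choose an orthonormal basis of $V$ in which $\int\Phi_i\overline{\Phi_j}\chi=\sigma_i\delta_{ij}$. By Step 1, at most $r$ of the $\sigma_i$ exceed $\sigma$. The interval $[\sigma,2\sigma]$ contains an open gap of length $\sigma/(n+1)$ free of the $\sigma_i$. Let $P$ project onto the basis vectors above this gap. Then
$$\operatorname{rank}P\le r,\qquad\int\|(1-P)\Phi\|^2\chi\le2n\sigma.$$

Integration by parts gives
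$$A_{ij}\sigma_j+\overline{A_{ji}}\,\sigma_i=-\int\Phi_i\overline{\Phi_j}\,\chi'.$$
Here $|\chi'|\le Cn\chi/\tau$ and $|A_{ij}+\overline{A_{ji}}|\le\alpha$. So for $\sigma_i$ above the gap and $\sigma_j$ below it,
$$|A_{ij}|\le\frac{Cn}\tau\cdot\frac{\sigma_i}{\sigma_i-\sigma_j}\le\frac{Cn^2}\tau.$$
Hence $\|PA(1-P)\|\le Cn^3/\tau$.

Put $\Psi(s)=e^{sPAP}P\Phi(0)$. We have $(P\Phi)'=PAP\,\Phi+PA(1-P)\Phi$ and $\|e^{sPAP}\|\le e^{\alpha|s|/2}$. Duhamel's formula therefore gives
$$\int_I\int_{\mathbb R}|p(x+s)-\Psi(s)(x)|^2w(x)\,dx\,ds\le\tau n^Ce^{Cn\tau}\kappa(T)^2.$$

For each $x$, the function $s\mapsto\Psi(s)(x)$ has order at most $r$. Its exponents satisfy $|\operatorname{Re}\zeta|\le\alpha/2\le r/|I|$, so it lies in $\mathcal E_r(I)$. In each $Q\in\mathcal Q_{2\tau}$, choose a point $x$ at which the $s$-integral above is at most its mean over $Q$. Put $p_Q(x+s)=\Psi(s)(x)$. Since $3Q\subset x+I$, and $w$ varies by a factor at most $e^{Cn\tau}$ there, the claim follows. ∎

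### Fine scales

Start with $T=S$. Suppose $T\subset S$ and $Z_{\tau_0}(T)>d$. As $\tau\to0$ we have $Z_\tau(T)\to3\nu(T)<d$. So there is a dyadic $\tau<\tau_0$ with $Z_\tau(T)\le d<Z_{2\tau}(T)$.

Since $\tau<n^{-2}$, both $w$ and the density of $\nu$ vary by a bounded factor over $O(L)$ consecutive intervals. In particular, the intervals with $q_T>1/2$ contribute at most $C\nu(T)\le d/2$ to $Z_{2\tau}(T)$. So Lemma 9 applies with $v(Q)=\nu(3Q)$, and gives $\delta'$ and $\mathcal B$.

Put $T'=T\setminus\bigcup\mathcal B$. Apply the induction hypothesis to the $p_Q$, $Q\in\mathcal B$, given by the Claim. Since $r\delta'\ge L$, we obtain
$$\kappa(T')\le\exp(C_\beta r^{1+\beta}\delta')\,\kappa(T),\qquad\nu(T')\le\nu(T)-c\delta'd/L^2.$$

Repeat this step. Since $\nu(S)\le d$, the numbers $\delta'\ge1/m$ have sum at most $CL^2$. So after finitely many steps we reach $T\subset S$ with
$$Z_{\tau_0}(T)\le d,\qquad\kappa(T)\le\exp(C_\beta L^2r^{1+\beta})\,\kappa(S).$$

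### Coarse scales

Every $Q\in\mathcal Q_{2\tau_0}$ outside $S_{2\tau_0}$ has $|Q\setminus T|\ge|Q|/2$. So the Claim and (2.1) give $\kappa(S_{2\tau_0})\le e^{Cr}\kappa(T)$.

For dyadic $\tau_0<\tau\le12\delta$ we have $Z_\tau(S_\tau)\le d$ by (7.1). Every $Q\in\mathcal Q_{2\tau}$ outside $S_{2\tau}$ has a child outside $S_\tau$. Since $n\tau\le r$, the Claim and (2.1) give $\kappa(S_{2\tau})\le e^{Cr}\kappa(S_\tau)$.

After $O(L)$ such steps we reach $\tau\ge12\delta$, where $S_\tau=\emptyset$. Altogether,
$$\log\frac{\kappa(\emptyset)}{\kappa(S)}\le C_\beta L^2(n\delta L^3)^{1+\beta}\le C_\beta L^{5+3\beta}\,n^{\beta_1}\,n\delta,$$
because $(n\delta)^\beta\le n^{\beta(1-\beta_1)}=n^{\beta_1}$. This proves the proposition for every exponent greater than $\beta_1$. ∎

## 8. Sharpness

For Theorem B(i), optimality is shown in [NNS]. For the other statements, let $\ell_k$ be the Lagrange basis polynomials for $n$ real nodes $\lambda_k$. The interpolation error formula gives, for real $\lambda$,
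$$\Big|e(\lambda x)-\sum_k\ell_k(\lambda)e(\lambda_kx)\Big|\le\frac{(2\pi|x|)^n}{n!}\prod_k|\lambda-\lambda_k|.\tag{8.1}$$

**Hadamard spectra.** Take $\lambda=1$ and $\lambda_k=2^k$ for $1\le k\le n$. The function on the left of (8.1) has $L^2$ norm at least 1. It is at most $2^{-n(n-1)/2}$ for $|x|\le2^{-n}/(2\pi)$. So the exponent in Theorem B(ii) is optimal.

**Failure of log-integrability.** Start with $f_0=e_1-1$. Suppose $f_j=\sum a_\lambda e_\lambda$ has a finite 3-Zygmund spectrum and $f_j(0)=0$. Take a large prime $p=p_j>\max|\lambda|$, and use the Erdős–Turán nodes
$$\lambda_k=32pk+(k^2\bmod p),\qquad1\le|k|\le h=(p-1)/2.$$

A nonzero difference $\lambda_k-\lambda_l$ determines $k-l$ and $k^2-l^2\bmod p$, and hence determines $(k,l)$. Differences involving a new node exceed all old differences in modulus. Each has at most one representation of each of the forms $\lambda_k-\lambda_l$, $\lambda_k-\lambda$ and $\lambda-\lambda_k$. So the enlarged spectrum is 3-Zygmund.

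For complex $|z|\le p$,
$$|\ell_k(z)|\le\prod_{i\ne0,k}\frac{32|i|+2}{32|k-i|-1}\le\frac{Cp^{1/4}\,h!^2}{(h-k)!\,(h+k)!}\le Cp^{1/4}.$$
By the Schwarz lemma, $|\ell_k(\lambda)-\ell_k(0)|\le C|\lambda|p^{-3/4}$. Define
$$f_{j+1}=\sum_\lambda a_\lambda\Big(e_\lambda-\sum_k\ell_k(\lambda)e_{\lambda_k}\Big).$$
Since $\sum a_\lambda=0$, we have $\|f_{j+1}-f_j\|_2\le C(f_j)\,p^{-1/4}$. By (8.1), $f_{j+1}(0)=0$. For large $p$, (8.1) also gives $|f_{j+1}|\le e^{-p}$ on $J_j=[c/(2p),c/p]$, with an absolute constant $c$.

Choose the primes to grow so fast that the $J_j$ are disjoint and $f=\lim f_j$ satisfies $\|f-f_{j+1}\|_2\le e^{-p_j}$. The old coefficients never change, so $f\ne0$, and its spectrum is 3-Zygmund. We have $\int_{J_j}|f|^2\le4e^{-2p_j}$. Jensen's inequality then gives $\int_{J_j}\log|f|\le-c/4$ for all large $j$. Hence $\log|f|\notin L^1$. This completes the proofs of Theorems B and C. ∎
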